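\documentclass[11pt]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{cor}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\ind}{\operatorname{ind}}
\newcommand{\nul}{\operatorname{nul}}
\newcommand{\aind}{\operatorname{anl-ind}}
\newcommand{\anul}{\operatorname{anl-nul}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hn}{\mathcal{H}^{n}}

\title{Failure of the Lower Morse Index Bound for Min-Max Hypersurfaces in Dimensions Five and Seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

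\begin{document}

\maketitle

\begin{abstract}
Morse theory predicts that a minimal hypersurface produced by a $p$-parameter min-max procedure has index plus nullity at least $p$, when counted with multiplicity. For bumpy metrics this is a theorem of Marques--Neves and Zhou. We show that for general smooth metrics it is false, by an arbitrarily large margin. On every closed manifold $N$ of dimension $5$ or $7$ with $H_{1}(N;\Z_{2}) \neq 0$, and for every $p$, we construct a smooth metric $g$ whose $p$-width is
\begin{equation*}
    \omega_{p}(N,g) = 2 \, \Hn_{g}(\Sigma),
\end{equation*}
where $\Sigma$ is a connected, strictly stable, one-sided minimal hypersurface whose double cover has index zero and nullity one. No other minimal hypersurface, with any multiplicities, has this area.

As consequences, the min-max hypersurfaces of nearby bumpy metrics are forced to bubble, and index plus nullity is not upper semicontinuous for Allen--Cahn solutions that converge with multiplicity two. The proof computes the width exactly, using a catenoid estimate with a sharp constant and a matching lower bound.
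\end{abstract}

\bigskip

Let $(N,g)$ be a closed, connected Riemannian manifold of dimension $n+1$. Its volume spectrum $\omega_{1}(N,g) \leq \omega_{2}(N,g) \leq \cdots$ is the sequence of min-max values of the area functional over $p$-parameter sweepouts (see Definition \ref{def: width}). By a \emph{minimal cycle} we mean a finite sum $\sum_{i} m_{i} M^{i}$ of distinct smooth, closed, connected, embedded minimal hypersurfaces, with $m_{i} \in \Z_{\geq 1}$. We say that it \emph{realises} $\omega_{p}$ if $\sum_{i} m_{i} \Hn_{g}(M^{i}) = \omega_{p}(N,g)$. For $2 \leq n \leq 6$, Almgren--Pitts theory shows that every $\omega_{p}$ is realised by a minimal cycle.

\bigskip

For a functional with good compactness properties, a $p$-parameter min-max value is attained at a critical point with $\ind \leq p \leq \ind + \nul$, and no non-degeneracy is needed for this \cite{LS}. For area, Marques--Neves \cite{MN16} (see also \cite{IMN}) proved the first inequality for every metric. It has since been extended to higher dimensions by Li \cite{Li}, and Gaudet--Talipov \cite{GT} have obtained an upper bound in higher codimension. The second inequality asks for a minimal cycle which realises $\omega_{p}$ and satisfies
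\begin{equation}\label{eqn: expected}
    p \leq \sum_{i} m_{i} \left( \aind(M^{i}) + \anul(M^{i}) \right).
\end{equation}
Here we have written it in a generous form. Each component is counted with its multiplicity, and the index and nullity of a one-sided component are computed on its double cover (see Section \ref{subsec: one-sided}).

\bigskip

For bumpy metrics, (\ref{eqn: expected}) holds by the work of Marques--Neves \cite{MN21} and the multiplicity one theorem of Zhou \cite{Zhou}. In dimension three, Chodosh--Mantoulidis \cite{CM} proved the corresponding result by means of the Allen--Cahn equation. For degenerate metrics the multiplicities in (\ref{eqn: expected}) are needed: Wang--Zhou \cite{WZ} found metrics on spheres for which $\omega_{2}$ is realised only by twice a degenerate stable equator. In their examples (\ref{eqn: expected}) holds with equality.

\bigskip

The natural approach to (\ref{eqn: expected}) for an arbitrary metric is to approximate by bumpy metrics and pass to the limit. This calls for upper semicontinuity of index plus nullity. The limit exists by Sharp \cite{Sharp}, but curvature may concentrate at finitely many points, where rescaling produces the bubbles studied by Chodosh--Ketover--Maximo \cite{CKM} and Buzano--Sharp \cite{BS}. For a bubbling sequence in a fixed metric with $3 \leq n \leq 6$, Workman \cite{Workman}, following a method of Da Lio--Gianocca--Rivi\`{e}re \cite{DGR}, bounded the limit superior of index plus nullity by the right hand side of (\ref{eqn: expected}) \emph{plus} the index and a weighted nullity of each bubble. The question is then whether bubbles can carry the topology of a sweepout, or whether the approximation can always be chosen so that they do not contribute.

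\bigskip

We show that they can carry almost all of it. The full statement is Theorem \ref{thm: main} below, and we begin with its main consequence.

\begin{cor}\label{cor: main}
    Let $N$ be a closed, connected manifold of dimension $5$ or $7$ with $H_{1}(N;\Z_{2}) \neq 0$, for instance a torus or a real projective space. For every $p \geq 1$ there is a smooth metric on $N$ for which $\omega_{p}$ is realised by exactly one minimal cycle, and for this cycle
    \begin{equation*}
        \sum_{i} m_{i} \left( \ind(M^{i}) + \nul(M^{i}) \right) = 0, \hspace{1cm} \sum_{i} m_{i} \left( \aind(M^{i}) + \anul(M^{i}) \right) = 2.
    \end{equation*}
\end{cor}

Thus (\ref{eqn: expected}) fails for every $p \geq 3$. Moreover, no function of the indices, nullities and multiplicities of a min-max hypersurface can bound the number of parameters that produced it.

\bigskip

In both of the standard approximations the lower index bound does hold, and so in both it must be lost in the limit.

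\begin{cor}\label{cor: approximations}
    Let $n \in \{4,6\}$ and $p \geq 2$, and let $g$ and $\Sigma$ be as in Theorem \ref{thm: main}.
    \begin{enumerate}
        \item Let $g_{k} \rightarrow g$ smoothly, with each $g_{k}$ bumpy, and let $M_{k}$ be a two-sided minimal hypersurface of index $p$ which realises $\omega_{p}(N,g_{k})$ with multiplicity one. Then $M_{k} \rightarrow 2\Sigma$ as varifolds, and $\max |A_{M_{k}}| \rightarrow \infty$.
        \item In the fixed metric $g$ there are solutions $u_{\varepsilon}$ of the Allen--Cahn equation, with $\ind(u_{\varepsilon}) \leq p \leq \ind(u_{\varepsilon}) + \nul(u_{\varepsilon})$, whose associated varifolds converge to $2\Sigma$ as $\varepsilon \rightarrow 0$.
    \end{enumerate}
\end{cor}

Chodosh--Mantoulidis \cite{CM} proved that index plus nullity is upper semicontinuous for Allen--Cahn solutions converging with multiplicity one. By point 2, at multiplicity two there is no bound at all in terms of the index and nullity of the limit, even for min-max solutions.

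\bigskip

We now describe the strategy. We divide a one-sided hypersurface $\Sigma$ into $p$ one-sided cells, each with a double cover of area $V$. We then choose a metric in which the hypersurface at height $h$ above $\Sigma$ has area $pV(1 - ah^{n})$. Opening a hole through this doubled sheet means passing a catenoidal barrier, of size $2\kappa h^{n}$ for a dimensional constant $\kappa$. The gain and the barrier scale in the same way, and we take
\begin{equation}\label{eqn: window}
    \frac{p-1}{p} \, 2\kappa < aV < 2\kappa.
\end{equation}
By the second inequality no cell can pay for its own neck, which gives $\omega_{p} \geq pV$ (Section \ref{sec: lower}). By the first, the $p$ cells together can pay for any $p-1$ necks. We use this to build a $p$-sweepout that stays below $pV$ except on one cube of parameters, where all $p$ necks are present. Scaling $h$ to zero fills in this cube, which gives $\omega_{p} \leq pV$ (Section \ref{sec: upper}). The $p$ directions in which area decreases from $2\Sigma$ come from necks of infinitesimal size, and the Jacobi operator does not see them. In the language of Bahri \cite{Bahri}, $2\Sigma$ behaves as a critical point at infinity.

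\bigskip

Several ingredients come from earlier work. The use of necks to lower a doubled sheet is the catenoid estimate of Ketover--Marques--Neves \cite{KMN}, where the gain is of order $h^{2}$ and always dominates. Wang--Zhou \cite{WZ} work in the opposite regime, with a metric so degenerate that the barrier always dominates. Lower bounds from the Borsuk--Ulam theorem, and sweepouts built from polynomials, go back to Gromov \cite{Gromov} and Guth \cite{Guth} (see also \cite{MN17}). What is new here is the borderline regime, in which the constant decides, and the sharing of the gain between cells.

\begin{thm}\label{thm: main}
    Let $n \geq 4$ be even, let $N$ be a closed, connected manifold of dimension $n+1$, and let $\Sigma \subset N$ be a closed, connected, embedded, one-sided hypersurface. For every $p \in \Z_{\geq 1}$ there is a smooth metric $g$ on $N$ such that:
    \begin{enumerate}
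        \item $\Sigma$ is totally geodesic, with $\ind(\Sigma) = \nul(\Sigma) = \aind(\Sigma) = 0$ and $\anul(\Sigma) = 1$,
        \item $\omega_{p}(N,g) = 2 \, \Hn_{g}(\Sigma)$,
        \item $2\Sigma$ is the only minimal cycle which realises $\omega_{p}(N,g)$.
    \end{enumerate}
\end{thm}

We need $n$ to be even so that $|h|^{n}$ is smooth, and we need $n > 2$ so that the catenoid lies in a slab. In the range $2 \leq n \leq 6$ this leaves ambient dimensions $5$ and $7$. We do not decide here whether (\ref{eqn: expected}) holds in dimensions $3$, $4$ and $6$, or on simply connected manifolds.

\tableofcontents

\section{Preliminaries}

Throughout, $n \geq 4$. We write $\alpha$ for the volume of the unit ball in $\R^{n}$, and
\begin{equation*}
    I(v) \coloneqq n \alpha^{1/n} v^{(n-1)/n}
\end{equation*}
for the Euclidean isoperimetric profile. For sets of finite perimeter we refer to \cite{Maggi}.

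\subsection{The Volume Spectrum}

Let $\mathcal{C}(N)$ be the space of sets of finite perimeter in $N$, with the $L^{1}$ topology. Let $\mathcal{Z}(N)$ be the space of their mod $2$ boundaries, with the flat topology. The map $\partial \colon \mathcal{C}(N) \rightarrow \mathcal{Z}(N)$ is a double cover, with deck transformation $\Omega \mapsto N \setminus \Omega$. We denote its class by $\bar{\lambda} \in H^{1}(\mathcal{Z}(N);\Z_{2})$ (see \cite{MN21}).

\begin{definition}\label{def: width}
    A $p$-sweepout is a continuous map $\Phi \colon X \rightarrow \mathcal{Z}(N)$ from a finite complex, with $\Phi^{*}\bar{\lambda}^{p} \neq 0$, which has no concentration of mass: the mass of $\Phi(x)$ in balls of radius $r$ tends to zero with $r$, uniformly in $x$ and in the ball. The $p$-width is
    \begin{equation*}
        \omega_{p}(N,g) \coloneqq \inf_{\Phi} \, \sup_{x \in X} \, \mathbf{M}_{g}(\Phi(x)),
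    \end{equation*}
    where the infimum is over all $p$-sweepouts and $\mathbf{M}_{g}$ denotes mass.
\end{definition}

We call a map to or from $\mathcal{C}(N)$ \emph{odd} if it intertwines taking complements with multiplication by $-1$.

\begin{rem}\label{rem: Borsuk Ulam}
    We use two standard facts. First, if $\mathcal{F} \colon \mathcal{C}(N) \rightarrow \R^{p}$ is odd and continuous, then every $p$-sweepout contains a cycle $\partial \Omega$ with $\mathcal{F}(\Omega) = 0$. Indeed, $\mathcal{F}$ induces a section of a rank $p$ bundle over $X$ whose top Stiefel--Whitney class is $\Phi^{*}\bar{\lambda}^{p}$. Second, an odd continuous map $S^{p} \rightarrow \mathcal{C}(N)$ descends to a map on $\mathbb{RP}^{p}$ which pulls $\bar{\lambda}$ back to the generator. This is a $p$-sweepout provided that it has no concentration of mass.
\end{rem}

\subsection{One-Sided Hypersurfaces, Index and Nullity}\label{subsec: one-sided}

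Let $\Sigma$ be as in Theorem \ref{thm: main}. Let $S \rightarrow \Sigma$ be its two-sided double cover, which is connected, and let $\iota$ be the deck transformation. Metrics and functions on $\Sigma$ will be lifted to $S$ without change of notation.

\bigskip

If $\Sigma$ is minimal, then $\ind(\Sigma)$ and $\nul(\Sigma)$ count the negative and zero eigenvalues of the Jacobi operator on functions $u$ on $S$ with $u \circ \iota = -u$. Following \cite{Workman}, the analytic index and nullity, $\aind(\Sigma)$ and $\anul(\Sigma)$, count these eigenvalues on all functions on $S$. For a two-sided hypersurface the two notions agree.

\bigskip

Given $L > 0$, we identify a tubular neighbourhood of $\Sigma$ with the quotient of $S \times [-2L-2, 2L+2]$ by $(x,t) \sim (\iota x, -t)$. We always take the representative with $t \geq 0$, so that $\Sigma = \{t = 0\}$, and we set $t = 2L+2$ on the rest of $N$. Our metrics will have the form
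\begin{equation}\label{eqn: metric}
    g = w(t)^{2/n} \, \hat{g}, \hspace{1cm} \hat{g} = g_{0} + \phi^{2} \, dt^{2} \ \text{ on the tubular neighbourhood}.
\end{equation}
Here $g_{0}$ is a metric on $\Sigma$, $\phi$ is a smooth positive function on $\Sigma$, $w$ is a positive function, and $\hat{g}$ is extended smoothly to $N$ in any way.

\subsection{Slicing}

For $E \subset S$ we write $|E|$ for its $g_{0}$-volume. For $D \subset S$ open we define the weighted perimeter
\begin{equation*}
    P(E;D) \coloneqq \int_{D \cap \partial^{*}E} \phi \, d\mathcal{H}^{n-1}_{g_{0}}.
\end{equation*}
Given $\Omega \in \mathcal{C}(N)$, we slice its \emph{complement}, and set
\begin{equation*}
    E_{t} \coloneqq \{x \in S \colon (x,t) \notin \Omega\}, \hspace{1cm} v_{D}(t) \coloneqq |E_{t} \cap D|, \hspace{1cm} P_{D}(t) \coloneqq P(E_{t};D).
\end{equation*}
Let $\mu_{D}$ be the push forward by $t$ of the $\hat{g}$-area measure of $\partial^{*}\Omega \cap (D \times (0,2L))$. The function $v_{D}$ has bounded variation. We take it to be right continuous, and write $dv_{D} = v_{D}' \, dt + d^{s}v_{D}$. Then
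\begin{equation}\label{eqn: slicing}
    \mu_{D} \geq \sqrt{(v_{D}')^{2} + P_{D}^{2}} \; dt + |d^{s}v_{D}|.
\end{equation}
This is the inequality behind Schwarz symmetrisation (compare \cite[Chapters 18 and 19]{Maggi}). To see it, let $(\nu_{x}, \nu_{t})$ be the unit normal and $d\sigma$ the area element of $\partial^{*}\Omega$ in the product metric $g_{0} + dt^{2}$. The $\hat{g}$-area element is $(\phi^{2}|\nu_{x}|^{2} + \nu_{t}^{2})^{1/2} d\sigma$. By the coarea formula, $\phi |\nu_{x}| \, d\sigma$ pushes forward to $P_{D} \, dt$. The push forward of $|\nu_{t}| \, d\sigma$ is at least $|dv_{D}|$. Now (\ref{eqn: slicing}) follows from the triangle inequality for $\R^{2}$-valued measures.

\subsection{The Catenoid}

The catenoid of unit waist in $\R^{n+1}$ is the hypersurface $\{|x| = R(|t|)\}$, where $R(0) = 1$ and $R$ is the strictly increasing solution of $\sqrt{1 + (R')^{2}} = R^{n-1}$. It lies in the slab $|t| < \eta$, where
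\begin{equation}\label{eqn: eta}
    \eta \coloneqq \int_{1}^{\infty} \frac{dr}{\sqrt{r^{2n-2} - 1}} \leq \int_{1}^{\infty} \frac{dr}{r^{2}\sqrt{r^{2} - 1}} = 1.
\end{equation}
We define
\begin{equation*}
    \kappa \coloneqq \alpha \eta^{1-n}, \hspace{1cm} \chi(s) \coloneqq \frac{n}{2} s^{n-2} - \frac{n-2}{2} s^{n}.
\end{equation*}
Note that $\chi \leq 1$ on $[0,\infty)$, that $\chi(0) = 0$, and that $\chi < 0$ on $[2,\infty)$. The next two lemmas say that $\kappa$ is the barrier for opening half of a neck of height one. The first gives the upper bound.

\begin{lem}\label{lem: neck}
    For every $\kappa_{1} > \kappa$ there are $\theta > 0$ and a smooth increasing function $\rho \colon [0,1] \rightarrow (0,\infty)$ with the following property. For all $s \geq 0$, the Euclidean area $A(s)$ of $\{|x| = s\rho(t), \, 0 < t < 1\}$ satisfies
    \begin{equation*}
        A(s) - \alpha (s\rho(1))^{n} \leq \kappa_{1} \chi(s) - \theta s^{n}.
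    \end{equation*}
\end{lem}

\begin{proof}
    Define $\eta_{1} < \eta$ by $\kappa_{1} = \alpha \eta_{1}^{1-n}$, and set $\rho(t) = R(\eta_{1}t)/\eta_{1}$. By concavity of the square root,
    \begin{equation*}
        R^{n-1} \sqrt{s^{-2} + (R')^{2}} \leq R^{2n-2} + \tfrac{1}{2}(s^{-2} - 1).
    \end{equation*}
    The equation for $R$ gives $(RR')' = nR^{2n-2} - 1$. Hence, for $s > 0$,
    \begin{equation*}
        \frac{\eta_{1}^{n}}{\alpha} A(s) = n s^{n} \int_{0}^{\eta_{1}} R^{n-1}\sqrt{s^{-2} + (R')^{2}} \, dt \leq s^{n} (RR')(\eta_{1}) + \eta_{1} \chi(s).
    \end{equation*}
    As $R' < R^{n-1}$, we may take $\theta = \alpha \eta_{1}^{-n} (R^{n} - RR')(\eta_{1}) > 0$.
\end{proof}

For the lower bound we calibrate by catenoids. For $0 < m \leq v$ let
\begin{equation*}
    \Psi_{m}(v) \coloneqq \int_{m}^{v} \sqrt{1 - I(m)^{2}/I(y)^{2}} \, dy,
\end{equation*}
and let $\Psi_{0}(v) = v$. These functions are $C^{1}$ and $1$-Lipschitz, and they satisfy
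\begin{eqnarray}
    \label{eqn: Psi far} \Psi_{m}(v) &\geq& v - (n-1)\eta m, \\
    \label{eqn: Psi near} \Psi_{m}(\alpha r^{n}) &\geq& \alpha r^{n} - \left( rI(m) - (n-1)m \right) \; \geq \; 0.
\end{eqnarray}
For (\ref{eqn: Psi far}), put $q = \sqrt{r^{2n-2} - 1}$. As $v \rightarrow \infty$, the quantity $v - \Psi_{m}(v)$ increases to $m + mn\int_{1}^{\infty} (r^{n-1} - q) \, dr$. This equals $(n-1)\eta m$, as one sees by integrating the identity $(r^{n} - rq)' = n(r^{n-1} - q) - (n-1)/q$. For (\ref{eqn: Psi near}), bound the integrand of $\Psi_{m}$ from below by $1 - I(m)/I(y) \geq 0$.

\begin{lem}\label{lem: calibration}
    Let $D \subset S$ be open, $\Omega \in \mathcal{C}(N)$ and $0 < \tau < L$. Suppose that $v_{D} = |D|$ on $[L,2L)$, and that $P_{D} \geq \lambda I(v_{D})$ on a subset of $(\tau,L)$ of measure $\ell$. Then for every $u > 0$ there is an $m \in [0,u]$ such that
    \begin{equation*}
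        \mu_{D}((\tau,2L)) \geq |D| + \Psi_{m}(u) - (n-1)\eta m + \lambda \ell I(m) - |v_{D}(\tau) - u|.
    \end{equation*}
\end{lem}

\begin{proof}
    Let $m = \min\{u, \inf_{[\tau,2L)} v_{D}\}$. By the Cauchy--Schwarz inequality,
    \begin{equation*}
        \sqrt{(v_{D}')^{2} + P_{D}^{2}} \geq \Psi_{m}'(v_{D}) \, |v_{D}'| + \frac{I(m)}{I(v_{D})} P_{D}
    \end{equation*}
    on $(\tau,2L)$, where the last term is omitted if $m = 0$. By (\ref{eqn: slicing}) and the chain rule, $\mu_{D}((\tau,2L))$ is therefore at least $\lambda \ell I(m)$ plus the total variation of $\Psi_{m}(v_{D})$ on $(\tau,2L)$.

    If $m < u$, then $\Psi_{m}(v_{D})$ has infimum zero, so its variation is at least $\Psi_{m}(|D|) + \Psi_{m}(v_{D}(\tau))$. If $m = u$, then $\Psi_{m}(u) = 0$, and the variation is at least $\Psi_{m}(|D|) - \Psi_{m}(v_{D}(\tau))$. In both cases it is at least $\Psi_{m}(|D|) + \Psi_{m}(u) - |v_{D}(\tau) - u|$. We conclude by applying (\ref{eqn: Psi far}) to $\Psi_{m}(|D|)$.
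\end{proof}

\section{The Cells}\label{sec: cells}

We now fix $p$, and choose $g_{0}$ and $\phi$. As $\Sigma$ is one-sided and $n \geq 3$, it contains $p$ disjoint embedded loops along which the normal is reversed. Let $\Sigma_{1}, \ldots, \Sigma_{p-1}$ be thin open tubular neighbourhoods of the first $p-1$ loops, and let $\Sigma_{p}$ be the complement of their closures. Each $\Sigma_{i}$ is a connected, one-sided domain with smooth boundary. Hence its preimage $S_{i} \subset S$ is connected.

\bigskip

In each $\Sigma_{i}$ we fix a coordinate ball $B_{i} = \{|x| < 3\} \subset\subset \Sigma_{i}$. When $i$ is understood, we write $D_{1}$ and $D_{2}$ for its two lifts to $S_{i}$, and we set $D_{0} = S_{i} \setminus \overline{D_{1} \cup D_{2}}$. We also fix a Morse function $f \colon \Sigma \rightarrow (0,1)$, and the constant
\begin{equation*}
    V \coloneqq (2 \cdot 3^{n} + 4)\alpha + 4.
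\end{equation*}
We want walls between the cells to be cheap, while no neck in a cell is cheaper than a Euclidean one.

\begin{lem}\label{lem: cells}
    There are constants $c_{0}, C_{0} > 0$ such that for every $\varepsilon > 0$ one can choose $g_{0}$ and $\phi$ with the following properties, for each $i$ and each set $E \subset S_{i}$ of finite perimeter.
    \begin{enumerate}
        \item\label{pt: volume} $|S_{i}| = V$, the metric $g_{0}$ is Euclidean on $B_{i}$, and $\phi = 1$ on $\{|x| \leq 1\} \subset B_{i}$.
        \item\label{pt: crude} $P(E;S_{i}) \geq c_{0} \min\{|E|, V - |E|\}^{(n-1)/n}$.
        \item\label{pt: sharp} If $|E| \leq \alpha$, then $P(E;D_{j}) \geq I(|E \cap D_{j}|)$ for $j = 1,2$, and $P(E;D_{0}) \geq 8 I(|E \cap D_{0}|)$.
        \item\label{pt: walls} $P(\{f < y\};S) \leq C_{0}$ for all $y$, and $\sum_{i} P(S_{i};S) \leq \varepsilon$.
    \end{enumerate}
\end{lem}

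\begin{proof}
    Let $K_{i}$ be the connected domain obtained from $S_{i}$ by removing a thin, closed, $\iota$-invariant collar of its boundary. Fix a metric $\bar{g}$ on $\Sigma$ which is Euclidean on each $B_{i}$, and in which each $K_{i}$ has volume greater than $V$. Write $|\cdot|_{\bar{g}}$ and $\bar{P}$ for volume and unweighted perimeter in $\bar{g}$. Given smooth positive functions $\mathfrak{v}$ and $\mathfrak{p}$ on $\Sigma$, we set
    \begin{equation*}
        g_{0} = \mathfrak{v}^{2/n} \bar{g}, \hspace{1cm} \phi = \mathfrak{p} \, \mathfrak{v}^{-(n-1)/n}.
    \end{equation*}
    Then $|\cdot|$ and $P$ are the $\bar{g}$-volume and $\bar{g}$-perimeter with densities $\mathfrak{v}$ and $\mathfrak{p}$. For constants $\Lambda > 1 > \varepsilon_{1} > \varepsilon_{2} > 0$, to be fixed in this order, we choose these densities as follows.
    \begin{itemize}
        \item $\varepsilon_{1} \leq \mathfrak{p} \leq \Lambda$ everywhere, and $\mathfrak{p} \geq 1$ on $K_{i}$. Moreover $\mathfrak{p} = 1$ on $\{|x| \leq 1\}$, $\mathfrak{p} = \Lambda$ on the part of $K_{i}$ outside the lifts of $\{|x| < 2\}$, and $\mathfrak{p} = \varepsilon_{1}$ on $\partial S_{i}$.
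        \item $\mathfrak{v} \leq 1$ everywhere, $\mathfrak{v} = 1$ on $B_{i}$, $\mathfrak{v} \leq \varepsilon_{2}$ on $S_{i} \setminus K_{i}$, and $|S_{i}| = V$.
    \end{itemize}
    For small $\varepsilon_{2}$ this is possible, and we have $|S_{i} \setminus K_{i}| \leq \alpha$. Point \ref{pt: volume} is clear. Point \ref{pt: walls} holds for small $\varepsilon_{1}$, with $C_{0}$ depending only on $\Lambda$, $f$ and $\bar{g}$.

    \bigskip

    For the other points we use the relative isoperimetric and trace inequalities. If $G \subset S$ is a connected smooth domain and $|G \setminus E|_{\bar{g}} \geq \alpha$, then
    \begin{equation}\label{eqn: relative isoperimetric}
        I(|E \cap G|_{\bar{g}}) + \int_{\partial G} \operatorname{tr} (1_{E}) \leq C \bar{P}(E;G).
    \end{equation}
    We only use finitely many domains $G$, all fixed in advance. So $C$ does not depend on $\Lambda$, $\varepsilon_{1}$ or $\varepsilon_{2}$. In each case the volume hypothesis follows from $\mathfrak{v} \leq 1$ and the choice of $V$.

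    Suppose that $|E| \leq \alpha$. For $j = 1,2$, let $G \subset D_{j}$ be the annulus $\{2 < |x| < 3\}$. The Euclidean isoperimetric inequality and (\ref{eqn: relative isoperimetric}) give
    \begin{equation*}
        I(|E \cap D_{j}|) \leq \bar{P}(E;D_{j}) + C\bar{P}(E;G) \leq P(E;D_{j}),
    \end{equation*}
    provided that $\Lambda \geq C+1$. As $I$ is subadditive, (\ref{eqn: relative isoperimetric}) on $D_{0} \cap K_{i}$ and on $D_{0}$ gives
    \begin{equation*}
        I(|E \cap D_{0}|) \leq C\bar{P}(E;D_{0} \cap K_{i}) + C\varepsilon_{2}^{(n-1)/n} \bar{P}(E;D_{0}) \leq \tfrac{1}{8} P(E;D_{0}),
    \end{equation*}
    provided that $\Lambda \geq 16C$ and $16C\varepsilon_{2}^{(n-1)/n} \leq \varepsilon_{1}$. This proves point \ref{pt: sharp}. For point \ref{pt: crude} we may assume that $|E| \leq V/2$. The same argument on $K_{i}$ and on $S_{i}$ then gives $I(|E|) \leq (C+1)P(E;S_{i})$.
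\end{proof}

\section{Lower Bound for the Width}\label{sec: lower}

\begin{proposition}\label{prop: lower}
    Let $0 < a_{+} < 2\kappa/V$. There are $\delta > 0$ and $L > 1$, depending only on $n$, $a_{+}$ and $c_{0}$, with the following property. If $g_{0}$ and $\phi$ are as in Lemma \ref{lem: cells}, for any $\varepsilon$, and
    \begin{equation}\label{eqn: w lower}
        w(t) \geq 1 - a_{+} \min\{t,\delta\}^{n} \hspace{0.5cm} \text{for } 0 \leq t \leq 2L,
    \end{equation}
    then the metric (\ref{eqn: metric}) satisfies $\omega_{p}(N,g) \geq pV$.
\end{proposition}

Write $a_{+}V = 2b\kappa$, so that $b < 1$. In this section $C$ denotes constants which depend only on $n$ and $c_{0}$. We first take $\delta$ small, and then $L$ large. Fix a continuous, non-decreasing function $\psi \colon [0,L] \rightarrow [0,V]$ such that
\begin{equation*}
    \psi(L-h) = V - \psi(h), \hspace{1cm} \psi(h) = 2\alpha \left( \frac{\min\{h,\delta\}}{\eta} \right)^{n} \ \text{ for } h \leq L/3.
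\end{equation*}
For $\Omega \in \mathcal{C}(N)$ and a cell $S_{i}$, we abbreviate $v = v_{S_{i}}$ and $P = P_{S_{i}}$. For $0 < \tau < \delta$ we define
\begin{equation*}
    h \coloneqq \frac{1}{V} \int_{0}^{L} (V - v) \, dt, \hspace{1cm} \mathcal{F}_{i}(\Omega) \coloneqq \frac{1}{\tau} \int_{0}^{\tau} v \, dt - \psi(h).
\end{equation*}
The function $\mathcal{F}_{i}$ is odd and continuous on $\mathcal{C}(N)$. If $\Omega$ is a thin slab about $\Sigma$ with a hole in it, then $\mathcal{F}_{i}(\Omega) = 0$ says that the hole is as large as the waist of the catenoid which spans the slab.

\bigskip

Let $\mu$ be the measure on $[0,2L)$ obtained by pushing forward the $\hat{g}$-area of the part of $\partial^{*}\Omega$ which lies over $\Sigma_{i}$. It equals $\mu_{S_{i}}$ together with a possible atom at $0$. We write $|\mu|$ for its total mass, and set
\begin{equation*}
    \mathcal{A} \coloneqq \int \min\{t,\delta\}^{n} \, d\mu.
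\end{equation*}

\begin{lem}\label{lem: one cell}
    If $\mathcal{F}_{i}(\Omega) = 0$, then $|\mu| - a_{+}\mathcal{A} \geq V - C(\tau/\delta)^{n}$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop: lower}]
    By Remark \ref{rem: Borsuk Ulam}, every $p$-sweepout contains a cycle $\partial\Omega$ with $\mathcal{F}_{1}(\Omega) = \cdots = \mathcal{F}_{p}(\Omega) = 0$. The cells are disjoint, so (\ref{eqn: w lower}) and Lemma \ref{lem: one cell} give $\mathbf{M}_{g}(\partial\Omega) \geq pV - pC(\tau/\delta)^{n}$. Now let $\tau \rightarrow 0$.
\end{proof}

The rest of this section proves Lemma \ref{lem: one cell}. We may assume that
\begin{equation}\label{eqn: contradiction}
    |\mu| - a_{+}\mathcal{A} < V.
\end{equation}
For small $\delta$ this gives $|\mu| \leq 10V/9$. Set $z = \min\{v, V-v\}$. By point \ref{pt: crude} of Lemma \ref{lem: cells}, for almost every $t$,
\begin{equation}\label{eqn: z}
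    P \geq c_{0} z^{(n-1)/n}, \hspace{0.5cm} \text{and hence} \hspace{0.5cm} z \leq CP.
\end{equation}

\subsection{Reduction to a Small Hole}

\begin{claim}\label{claim: cap}
    We may assume that $v = V$ on $[L,2L)$.
\end{claim}

\begin{proof}
    We first show that $\mu((L,2L)) \geq z(L)$. If not, then $y(t) = z(L) - \mu((L,t])$ is positive and non-increasing on $[L,2L)$. By (\ref{eqn: slicing}) we have $z \geq y$, and so $-y' \geq P \geq c_{0} y^{(n-1)/n}$ almost everywhere. As $y(L) \leq V$, this is impossible once $L > nV^{1/n}/c_{0}$.

    We may therefore replace the part of $\Omega$ in $S_{i} \times (L,2L)$ either by the empty set or by all of $S_{i} \times (L,2L)$, without increasing $\mu([L,2L))$. This does not change $\mathcal{F}_{i}(\Omega)$, and it does not increase $|\mu| - a_{+}\mathcal{A}$. In the second case we then pass to the complement of $\Omega$.
\end{proof}

\begin{claim}\label{claim: h small}
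    We have $h \leq L/3$.
\end{claim}

\begin{proof}
    Suppose that $h > L/3$. By (\ref{eqn: z}), $\int z \, dt \leq C$. Hence, for large $L$, the set of $t \in (\tau,L)$ with $v(t) \leq V/2$ has measure at least $L/4$, and it contains a point where $v \leq C/L$. At some point of $(0,\tau)$ we have $v \geq \psi(h) \geq \psi(\delta)$, and $v(L) = V$. Thus
    \begin{equation*}
        |\mu| \geq \int |dv| \geq V + \psi(\delta) - C/L.
    \end{equation*}
    By (\ref{eqn: eta}), $a_{+}\delta^{n}V = b\eta\psi(\delta) \leq b\psi(\delta)$. Therefore
    \begin{equation*}
        |\mu| - a_{+}\mathcal{A} \geq (1 - a_{+}\delta^{n})|\mu| \geq V + (1 - b - a_{+}\delta^{n})\psi(\delta) - C/L.
    \end{equation*}
    For $\delta$ small and $L$ large this contradicts (\ref{eqn: contradiction}).
\end{proof}

We set
\begin{equation*}
    k \coloneqq \min\{h,\delta\}, \hspace{1cm} r \coloneqq k/\eta, \hspace{1cm} v_{*} \coloneqq \alpha r^{n}.
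\end{equation*}
By Claim \ref{claim: h small}, the mean value of $v$ on $(0,\tau)$ is $2v_{*}$.

\subsection{Flatness of the Sheet}

Next we show that most of $\partial\Omega$ lies at a single height. This uses the connectedness of $S_{i}$, through (\ref{eqn: z}), and it is the reason for taking $\Sigma$ one-sided. Let $\ell$ be the measure of $\{t \in (\tau,L) \colon v(t) \leq \alpha\}$.

\begin{claim}\label{claim: flat}
    We have $|\mu| \geq V - 2v_{*}$ and $\mathcal{A} \leq C(k+\tau)^{n}$. If $\tau \leq \delta k$, then moreover
    \begin{equation*}
        \mathcal{A} \leq (1 + C\delta)Vk^{n}, \hspace{1cm} \ell \geq (1 - C\delta)k.
    \end{equation*}
\end{claim}

\begin{proof}
    At some point of $(0,\tau)$ we have $v \leq 2v_{*}$. Hence $|\mu| \geq \int |dv| \geq V - 2v_{*}$. Define the excess $\mathcal{Y} \coloneqq |\mu| - V + 2v_{*}$. By (\ref{eqn: contradiction}),
    \begin{equation}\label{eqn: Y}
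        0 \leq |\mu| - \int |dv| \leq \mathcal{Y} \leq C(\mathcal{A} + k^{n}) \leq C\delta^{n}.
    \end{equation}
    Let $\mu'$ be the density of the absolutely continuous part of $\mu$. By (\ref{eqn: slicing}) we have $P^{2} \leq 2\mu'(\mu' - |v'|)$ and $\int (\mu' - |v'|) \, dt \leq \mathcal{Y}$. So for every Borel function $\zeta \geq 0$,
    \begin{equation}\label{eqn: tilt}
        \int \zeta P \, dt \leq \left( 2\mathcal{Y} \int \zeta^{2} \, d\mu \right)^{1/2}.
    \end{equation}

    Let $t_{*} = \inf\{t > \tau \colon v(t) \geq V/2\} \in [\tau,L]$. We have $v \geq V/4$ after $t_{*}$, since otherwise $|\mu| \geq 3V/2 - 2v_{*} > 10V/9$. Thus by (\ref{eqn: z}), almost everywhere,
    \begin{equation}\label{eqn: step function}
        v \leq CP \ \text{ on } (\tau,t_{*}), \hspace{1cm} V - v \leq CP \ \text{ on } (t_{*},L).
    \end{equation}
    Integrating, and using (\ref{eqn: tilt}) with $\zeta = 1$, we obtain
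    \begin{equation}\label{eqn: heights}
        |h - t_{*}| \leq \tau + C\sqrt{\mathcal{Y}}, \hspace{1cm} \ell \geq t_{*} - \tau - C\sqrt{\mathcal{Y}}.
    \end{equation}

    We now write $\mathcal{A} = \int_{0}^{\delta} nt^{n-1} \mu((t,2L)) \, dt$. For $t \leq t_{*}$ we use $\mu((t,2L)) \leq V + \mathcal{Y}$. For $t > t_{*}$ we have $\mu([0,t]) \geq v(t) - 2v_{*}$, and so by (\ref{eqn: step function}),
    \begin{equation*}
        \mu((t,2L)) \leq \mathcal{Y} + V - v(t) \leq \mathcal{Y} + CP(t).
    \end{equation*}
    Applying (\ref{eqn: tilt}) with $\zeta = t^{n-1} 1_{(0,\delta)}$ gives
    \begin{equation*}
        \mathcal{A} \leq V \min\{t_{*},\delta\}^{n} + \delta^{n}\mathcal{Y} + C\delta^{(n-2)/2}\sqrt{\mathcal{A}\mathcal{Y}}.
    \end{equation*}
    As $n \geq 4$, it follows from (\ref{eqn: Y}) and (\ref{eqn: heights}) that
    \begin{equation}\label{eqn: A}
        \mathcal{A} \leq V \left( k + \tau + C\sqrt{\mathcal{Y}} \right)^{n} + C\delta(\mathcal{A} + k^{n}).
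    \end{equation}
    By (\ref{eqn: Y}) we also have $\mathcal{Y}^{n/2} \leq C\delta(\mathcal{A} + k^{n})$. So for small $\delta$, (\ref{eqn: A}) gives $\mathcal{A} \leq C(k+\tau)^{n}$, and then $\mathcal{Y} \leq C(k+\tau)^{n}$. If $\tau \leq \delta k$, this yields $\tau + \sqrt{\mathcal{Y}} \leq C\delta k$. The last two assertions now follow from (\ref{eqn: A}) and (\ref{eqn: heights}).
\end{proof}

If $k < \tau/\delta$, then the first two assertions of Claim \ref{claim: flat} already prove Lemma \ref{lem: one cell}. So we assume from now on that $\tau \leq \delta k$, and we contradict (\ref{eqn: contradiction}).

\subsection{The Cost of the Neck}

\begin{claim}\label{claim: neck cost}
    We have $|\mu| \geq V + (2\eta - C\delta)v_{*}$.
\end{claim}

\begin{proof}
    Write $v_{j} = v_{D_{j}}(\tau)$. By point \ref{pt: sharp} of Lemma \ref{lem: cells}, we may apply Lemma \ref{lem: calibration} to $D_{1}$ and $D_{2}$, with $\lambda = 1$ and $u = v_{*}$. For $m \in [0,v_{*}]$ put $J = rI(m) - (n-1)m$. By (\ref{eqn: Psi near}) and (\ref{eqn: eta}), $\Psi_{m}(v_{*}) \geq v_{*} - J \geq \eta(v_{*} - J)$. Since $\ell \geq (1 - C\delta)\eta r$ and $rI(m) \leq nv_{*}$, we also have $\ell I(m) - (n-1)\eta m \geq \eta J - C\delta v_{*}$. Hence
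    \begin{equation*}
        \mu_{D_{j}}((\tau,2L)) \geq |D_{j}| + (\eta - C\delta)v_{*} - |v_{j} - v_{*}|, \hspace{1cm} j = 1,2.
    \end{equation*}
    We apply Lemma \ref{lem: calibration} to $D_{0}$ with $\lambda = 8$ and $u = 2v_{*}$. For $m \leq 2v_{*}$ we have $I(m) \geq nm/(2r)$. As $\ell \geq \eta r/2$, this gives $8\ell I(m) \geq 2n\eta m$. Together with (\ref{eqn: Psi far}) we obtain
    \begin{equation*}
        \mu_{D_{0}}((\tau,2L)) \geq |D_{0}| + 2v_{*} - |v_{0} - 2v_{*}|.
    \end{equation*}
    After adding these three inequalities, it remains to check that
    \begin{equation}\label{eqn: bookkeeping}
        \mu([0,\tau]) + 2v_{*} - |v_{0} - 2v_{*}| \geq |v_{1} - v_{*}| + |v_{2} - v_{*}|.
    \end{equation}

    The sets $D_{1} \times \{0\}$ and $D_{2} \times \{0\}$ are the two sides of $B_{i}$, so $\mu(\{0\}) \geq |v_{D_{1}}(0+) - v_{D_{2}}(0+)|$. By (\ref{eqn: slicing}) it follows that $\mu([0,\tau]) \geq |v_{1} - v_{2}|$. Since $v$ has mean value $2v_{*}$ on $(0,\tau)$, we also have $\mu([0,\tau]) \geq |v_{0} + v_{1} + v_{2} - 2v_{*}|$.

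    If $v_{0} \leq 2v_{*}$, the left hand side of (\ref{eqn: bookkeeping}) equals $\mu([0,\tau]) + v_{0}$. This is at least $\max\{|v_{1} - v_{2}|, |v_{1} + v_{2} - 2v_{*}|\}$, which is the right hand side. If $v_{0} > 2v_{*}$, the left hand side is at least $v_{1} + v_{2} + 2v_{*}$, and again (\ref{eqn: bookkeeping}) holds.
\end{proof}

Finally, $a_{+}Vk^{n} = 2b\eta v_{*}$. So Claims \ref{claim: flat} and \ref{claim: neck cost} give
\begin{equation*}
    |\mu| - a_{+}\mathcal{A} \geq V + \left( 2\eta(1-b) - C\delta \right) v_{*} \geq V
\end{equation*}
for small $\delta$. This contradicts (\ref{eqn: contradiction}), and completes the proof of Lemma \ref{lem: one cell}.

\section{Upper Bound for the Width}\label{sec: upper}

\begin{proposition}\label{prop: upper}
    Let $a_{-}$ satisfy $pa_{-}V > 2(p-1)\kappa$, and let $\delta \in (0,1)$ and $L > 1$. There are $T \in (0,\delta)$ and $\varepsilon > 0$ with the following property. If $g_{0}$ and $\phi$ are as in Lemma \ref{lem: cells} for this $\varepsilon$, and $\hat{g}$ is as in (\ref{eqn: metric}), then there is a $w_{\infty} > 0$ such that $\omega_{p}(N,g) \leq pV$ whenever
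    \begin{equation}\label{eqn: w upper}
        w(t) \leq 1 - a_{-}\min\{t,T\}^{n} \ \text{ for all } t, \hspace{1cm} w(t) \leq w_{\infty} \ \text{ for } t \geq 2L+1.
    \end{equation}
\end{proposition}

Choose $\kappa_{1} > \kappa$ such that
\begin{equation*}
    \beta \coloneqq pa_{-}V - 2(p-1)\kappa_{1} > 0,
\end{equation*}
and let $\rho$ and $\theta$ be given by Lemma \ref{lem: neck}. We shall take $T$ small depending only on $n$, $a_{-}$, $\kappa_{1}$, $\delta$ and $C_{0}$. In particular $T$ does not depend on $\varepsilon$.

\bigskip

For $i = 1, \ldots, p$, let $N_{i}$ be the part of $\{t < 2L+1\}$ which lies over $\Sigma_{i}$, and let $N_{0} = \{t > 2L+1\}$. These open sets cover $N$ up to a union of hypersurfaces $\mathcal{W}$. By point \ref{pt: walls} of Lemma \ref{lem: cells}, once $T$ is fixed we may choose $\varepsilon$, and then $w_{\infty}$, so that
\begin{equation}\label{eqn: walls}
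    \Hn_{g}(\mathcal{W}) \leq (2L+1)\varepsilon + pVw_{\infty} \leq \beta T^{n}.
\end{equation}
We write $V_{T} \coloneqq V(1 - a_{-}T^{n})$. We fix a Morse function $f_{0} \colon N \rightarrow (0,1)$, and decrease $w_{\infty}$ so that its level sets in $N_{0}$ have $g$-area at most $V_{T}$.

\subsection{Sweeping Out One Cell}

For $0 < h \leq T$ and $0 \leq s \leq 1/(h\rho(1))$, consider the slab of height $h$ with a hole over $B_{i}$,
\begin{equation*}
    \Omega_{i}(h,s) \coloneqq \left( N_{i} \cap \{t < h\} \right) \setminus \{|x| \leq sh\rho(t/h)\}.
\end{equation*}
The hole lies where $\hat{g}$ is Euclidean. The boundary of $\Omega_{i}(h,s)$ in $N_{i}$ consists of $S_{i} \times \{h\}$ with two discs removed, together with two half necks. By (\ref{eqn: w upper}) its $g$-area is at most
\begin{equation*}
    (1 - a_{-}h^{n})\left( V - 2\alpha(sh\rho(1))^{n} \right) + 2h^{n}A(s).
\end{equation*}
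If $a_{-}\alpha\rho(1)^{n}T^{n} \leq \theta$, then Lemma \ref{lem: neck} gives
\begin{equation}\label{eqn: catenoid estimate}
    \Hn_{g}(N_{i} \cap \partial\Omega_{i}(h,s)) \leq V - a_{-}Vh^{n} + 2\kappa_{1}h^{n}\chi(s).
\end{equation}

Let $\bar{s} = 1/(T\rho(1))$, which exceeds $2$ for small $T$. We sweep out $N_{i}$ in three stages. We fill $\Omega_{i}(T,\bar{s})$ by sublevel sets of $f$, then we close the hole, and then we raise the sheet. To record this, define a Borel function $F$ almost everywhere on $N$, by $F = f_{0}$ on $N_{0}$, and on $N_{i}$ by
\begin{equation*}
    F \coloneqq \begin{cases}
        3i - 2 + f, & \text{on } \Omega_{i}(T,\bar{s}), \\
        3i - s/\bar{s}, & \text{on } \{t < T, \ |x| = sT\rho(t/T)\}, \ 0 \leq s \leq \bar{s}, \\
        3i + (t-T)/(2L+1), & \text{on } \{t \geq T\}.
    \end{cases}
\end{equation*}
All level sets of $F$ have measure zero. For $y \in [3i-2, 3i+1)$, let $\Gamma_{y}$ be the mod $2$ boundary of $\{F < y\}$, restricted to $N_{i}$. We define the $i$-th \emph{window} to be the interval $(3i - 2/\bar{s}, \, 3i)$. It corresponds to $0 < s < 2$.

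\begin{claim}\label{claim: cell cost}
    Let $y_{1}, \ldots, y_{q} \in [3i-2, 3i+1)$. Then
    \begin{equation*}
        \mathbf{M}_{g}(\Gamma_{y_{1}} + \cdots + \Gamma_{y_{q}}) \leq qV_{T} + 2\kappa_{1}T^{n}.
    \end{equation*}
    The last term may be omitted if no $y_{j}$ lies in the $i$-th window.
\end{claim}

\begin{proof}
    Consider first a single value $y$. In the third stage, $\mathbf{M}_{g}(\Gamma_{y}) \leq V_{T}$ by (\ref{eqn: w upper}). In the second stage the assertion follows from (\ref{eqn: catenoid estimate}) and the properties of $\chi$. In the first stage, (\ref{eqn: catenoid estimate}) and point \ref{pt: walls} of Lemma \ref{lem: cells} give
    \begin{equation*}
        \mathbf{M}_{g}(\Gamma_{y}) \leq V_{T} + 2\kappa_{1}T^{n}\chi(\bar{s}) + C_{0}T.
    \end{equation*}
    This is at most $V_{T}$ for small $T$, because $T^{n}\chi(\bar{s}) \rightarrow -\frac{n-2}{2}\rho(1)^{-n}$ as $T \rightarrow 0$.

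    It remains to treat the case where $q' \geq 2$ of the values lie in the first two stages. For each of these, the part of $\Gamma_{y}$ outside $S_{i} \times \{T\}$ has mass at most $2\alpha + (2n\alpha + C_{0})T$. Since we add mod $2$, the sheet $S_{i} \times \{T\}$ is counted at most once. So the sum of these $q'$ chains has mass at most $V + q'(2\alpha + (2n\alpha + C_{0})T)$. As $V \geq 4\alpha + 4$, this is at most $q'V_{T}$ for small $T$.
\end{proof}

\subsection{The Sweepout}

\begin{proof}[Proof of Proposition \ref{prop: upper}]
    Identify $S^{p}$ with the set of non-zero real polynomials $Q$ of degree at most $p$, modulo positive scalars. Define
    \begin{equation*}
        \Omega_{Q} \coloneqq \bigcup_{i=0}^{p} \left( N_{i} \cap \{(-1)^{i-1} Q(F) > 0\} \right).
    \end{equation*}
    The level sets of $F$ are null, so $Q \mapsto \Omega_{Q}$ is an odd continuous map $S^{p} \rightarrow \mathcal{C}(N)$. For $i \geq 1$, the restriction of $\partial\Omega_{Q}$ to $N_{i}$ is the sum of the $\Gamma_{y}$ over the points $y \in [3i-2,3i+1)$ at which $Q$ changes sign. Each sign change in $(0,1)$ contributes mass at most $V_{T}$ in $N_{0}$, and there are at most $p$ sign changes in all.

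    If some window contains no root of $Q$, then Claim \ref{claim: cell cost} and (\ref{eqn: walls}) give
    \begin{equation*}
        \mathbf{M}_{g}(\partial\Omega_{Q}) \leq pV_{T} + 2(p-1)\kappa_{1}T^{n} + \beta T^{n} = pV.
    \end{equation*}
    The remaining polynomials are $\pm Q_{\mathbf{s}}$ for $\mathbf{s} \in (0,2)^{p}$, where
    \begin{equation*}
        Q_{\mathbf{s}}(y) \coloneqq \prod_{i=1}^{p} (3i - s_{i}/\bar{s} - y).
    \end{equation*}
    The map $\mathbf{s} \mapsto Q_{\mathbf{s}}$ embeds the closed cube $[0,2]^{p}$ in $S^{p}$, with image disjoint from its antipodal image. For $0 < h \leq T$, let $\Omega(h,\mathbf{s}) = \bigcup_{i} \Omega_{i}(h,s_{i})$, and let $\Omega(0,\mathbf{s}) = \emptyset$. Our choice of signs gives $\Omega_{Q_{\mathbf{s}}} = \Omega(T,\mathbf{s})$.

    Up to a null set, $\Omega(h,\mathbf{s})$ is the slab $\{t < h\}$ with at most $p$ holes, so its boundary has no mass on $\mathcal{W}$. If $\mathbf{s} \in \partial[0,2]^{p}$, then $\chi(s_{i}) \leq 0$ for at least one $i$. In this case (\ref{eqn: catenoid estimate}) gives
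    \begin{equation}\label{eqn: cone}
        \mathbf{M}_{g}(\partial\Omega(h,\mathbf{s})) \leq pV - \beta h^{n} \hspace{1cm} \text{for all } 0 \leq h \leq T.
    \end{equation}
    We now change the map on the cube. With $\mathbf{1} = (1, \ldots, 1)$, we send
    \begin{equation*}
        \mathbf{1} + \lambda(\mathbf{s} - \mathbf{1}) \mapsto \Omega(\lambda T, \mathbf{s}), \hspace{1cm} \mathbf{s} \in \partial[0,2]^{p}, \ \lambda \in [0,1],
    \end{equation*}
    and on the antipodal cube we take complements. This agrees with the old map at $\lambda = 1$, and it is $L^{1}$-continuous, including at $\lambda = 0$. We have obtained an odd continuous map $S^{p} \rightarrow \mathcal{C}(N)$, and by (\ref{eqn: cone}) all of its boundaries have mass at most $pV$.

    Each of these boundaries lies in the union of $\mathcal{W}$ and a bounded number of level sets of $t$, $f$ and $f_{0}$, and of hypersurfaces of revolution with monotone profile and radius at most one. None of these families concentrates mass. By Remark \ref{rem: Borsuk Ulam} we have a $p$-sweepout, and so $\omega_{p}(N,g) \leq pV$.
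\end{proof}

\section{Proof of the Theorem}

Choose $a_{-} < a < a_{+}$, all satisfying (\ref{eqn: window}). We fix the remaining data in the following order:
\begin{itemize}
    \item $c_{0}$ and $C_{0}$ from Lemma \ref{lem: cells},
    \item $\delta$ and $L$ from Proposition \ref{prop: lower},
    \item $T$ and $\varepsilon$ from Proposition \ref{prop: upper},
    \item $g_{0}$ and $\phi$ from Lemma \ref{lem: cells}, then the extension $\hat{g}$, and then $w_{\infty}$.
\end{itemize}
As $T < \delta$, there is a smooth positive function $w$ which equals $1 - at^{n}$ near $0$, is constant on $[2L+1,\infty)$, and satisfies (\ref{eqn: w lower}) and (\ref{eqn: w upper}) strictly for $t > 0$. Since $n$ is even, $w(t)$ is a smooth function on $N$.

\bigskip

The quotient $(1 - w(t)^{\vartheta})/t^{n}$ is continuous in $(\vartheta,t)$ up to $t = 0$, where it equals $\vartheta a$. So $w^{\vartheta}$ also satisfies (\ref{eqn: w lower}) and (\ref{eqn: w upper}), for all $\vartheta$ in an open interval $\mathcal{J}$ about $1$. We set
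\begin{equation*}
    g_{\vartheta} \coloneqq w^{2\vartheta/n} \, \hat{g}, \hspace{1cm} \vartheta \in \mathcal{J}.
\end{equation*}
By Propositions \ref{prop: lower} and \ref{prop: upper},
\begin{equation*}
    \omega_{p}(N,g_{\vartheta}) = pV = |S| = 2 \, \Hn_{g_{\vartheta}}(\Sigma).
\end{equation*}
This is point 2 of Theorem \ref{thm: main}.

\bigskip

Locally, reflection in $\Sigma$ is an isometry, so $\Sigma$ is totally geodesic. The graph of a small function $u$ over $S$ has area
\begin{equation*}
    \int_{S} w(|u|)^{\vartheta} \sqrt{1 + \phi^{2}|\nabla u|^{2}} \, d\Hn_{g_{0}}.
\end{equation*}
As $n \geq 4$, the second variation at $u = 0$ is $\int_{S} \phi^{2}|\nabla u|^{2}$. This form is non-negative. As $S$ is connected, its kernel consists of the constants, and no non-zero constant satisfies $u \circ \iota = -u$. This proves point 1. Point 3 follows from the next claim.

\begin{claim}\label{claim: Sard}
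    For almost every $\vartheta \in \mathcal{J}$, the only minimal cycle of mass $pV$ in $(N,g_{\vartheta})$ is $2\Sigma$.
\end{claim}

\begin{proof}
    By repeating components, we regard a minimal cycle as a minimal immersion of a closed, possibly disconnected, manifold $M$. There are countably many choices of $M$, so we fix one. Let $\mathcal{S}$ be the set of pairs $(\vartheta,\varphi)$ such that $\varphi \colon M \rightarrow (N,g_{\vartheta})$ is a minimal immersion of area $pV$ whose image is not contained in $\Sigma$. We must show that the projection of $\mathcal{S}$ to $\mathcal{J}$ is a null set. In the smooth topology $\mathcal{S}$ is separable and metrisable, so it suffices to argue near one point $(\vartheta_{0},\varphi_{0}) \in \mathcal{S}$.

    Let $K$ be the finite dimensional space of Jacobi fields of $\varphi_{0}$. Up to reparametrisation, immersions near $\varphi_{0}$ are normal graphs over it. By the implicit function theorem we solve the minimal surface equation modulo $K$. This gives a smooth family of graphs $\varphi_{\vartheta,\xi}$, defined for $(\vartheta,\xi)$ near $(\vartheta_{0},0)$ in $\mathcal{J} \times K$, which includes every $g_{\vartheta}$-minimal graph close to $\varphi_{0}$.

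    Let $\mathcal{G}(\vartheta,\xi)$ be the $g_{\vartheta}$-area of $\varphi_{\vartheta,\xi}$. As $\varphi_{0}$ is minimal, and $w < 1$ away from $\Sigma$,
    \begin{equation*}
        \partial_{\vartheta}\mathcal{G}(\vartheta_{0},0) = \int_{M} \log (w \circ \varphi_{0}) < 0.
    \end{equation*}
    So near $(\vartheta_{0},0)$ the set $\{\mathcal{G} = pV\}$ is the graph $\vartheta = \Theta(\xi)$ of a smooth function. If a point of this graph corresponds to a minimal immersion, then $\partial_{\xi}\mathcal{G} = 0$ there, and hence $d\Theta(\xi) = 0$. The relevant $\vartheta$ are therefore critical values of $\Theta$, and they form a null set by Sard's theorem.
\end{proof}

Taking $g = g_{\vartheta}$ for any $\vartheta$ given by Claim \ref{claim: Sard} completes the proof of Theorem \ref{thm: main}.

\section{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{cor: main}]
    By Theorem \ref{thm: main} we only need a connected, one-sided hypersurface in $N$. By duality $H_{n}(N;\Z_{2}) \neq 0$. A non-zero class is represented by a closed embedded hypersurface, and some component of it does not separate $N$. If this component is two-sided, we join its two sides by a thin tube along an arc in its complement. A unit normal carried through the tube returns reversed, so the resulting hypersurface is one-sided.
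\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: approximations}]
    The hypersurfaces $M_{k}$ in point 1 exist by \cite{MN21,Zhou}. The $p$-width depends continuously on the metric \cite{IMN}, so their areas converge to $\omega_{p}(N,g)$. By Sharp's compactness theorem for varying metrics \cite[Theorem A.6]{Sharp}, a sequence with bounded area and index subconverges, as varifolds, to a minimal cycle of $(N,g)$. By Theorem \ref{thm: main} every such limit is $2\Sigma$.

    Suppose that the curvature were bounded along a subsequence. Then the convergence would be smooth, with two locally ordered sheets, and $M_{k}$ would be a graph over $S$. The Jacobi operators of $M_{k}$ would converge to that of $S$, whose second eigenvalue is positive. This would give $p = \ind(M_{k}) \leq 1$, a contradiction.

    \bigskip

    For point 2 we combine three known results. For small $\varepsilon$, Gaspar--Guaraco \cite{GG} find a solution $u_{\varepsilon}$ at the $p$-th Allen--Cahn min-max level, with $\ind(u_{\varepsilon}) \leq p \leq \ind(u_{\varepsilon}) + \nul(u_{\varepsilon})$. By Dey \cite{Dey}, the normalised energies of these solutions converge to $\omega_{p}(N,g)$. By Guaraco \cite{Guaraco}, for $n \leq 6$ the varifolds associated to solutions of bounded energy and index subconverge to a minimal cycle, whose mass is the limit of the normalised energies. By Theorem \ref{thm: main} this cycle is $2\Sigma$.
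\end{proof}

\end{document}
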